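\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Wb}{\mathbb{W}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hg}{\mathcal{H}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title{Branching Brownian Motion:\\ A Sharp Isoperimetric Inequality for Unscaled Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsection*{Abstract}
We prove an isoperimetric inequality for the paths of a dyadic branching Brownian motion. Let $w$ be the critical Fisher--KPP travelling wave. If a set of paths is followed by some particle with probability $w(x)$, then its $\rho$-neighbourhood is followed with probability at least $w(x+\rho)$. This holds for every set, time horizon and dimension, and it is sharp. Consequently the maximum over particles of any $1$-Lipschitz functional of the path fluctuates no more than the limit law of the rightmost particle. We locate every such maximum to within a universal constant, and count the particles in an arbitrary set of paths up to constant factors and a bounded enlargement of the set. We also treat branching random walks and a class of multiscale fields with no tree structure.

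\section{Introduction}

The growth of a branching Brownian motion (BBM) along rescaled paths was studied by Git \cite{Git}. Harris and Roberts \cite{HR1,HR2} dispensed with the rescaling, and found the almost sure growth rate of the number of particles in a tube about a smooth function. They showed that their formula can fail for rapidly oscillating functions, and left open whether the growth is then deterministic at all.

The finest results on extremes also concern the unscaled process. The rightmost particle stays within $O(1)$ of a deterministic position \cite{KPP,McK,Bra}. The same is true of the consistent maximal displacement (Roberts \cite{Rob}, Berestycki, Berestycki and Schweinsberg \cite{BBS}), of the maximum when the variance decreases in time (Maillard and Zeitouni \cite{MZ}), and of the largest modulus in $\Rb^d$ (Mallein \cite{Mal}). In these three cases tightness comes from barrier estimates designed for the functional in question. Dekking and Host \cite{DH}, Bramson and Zeitouni \cite{BZ} and Fang \cite{Fang} prove tightness for branching random walks without such estimates, but for the final position of a particle.

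We show that one inequality, valid for all sets of paths, lies behind this concentration. It is the counterpart for BBM of the Gaussian isoperimetric inequality of Borell \cite{Bor} and Sudakov and Tsirelson \cite{ST}, with the critical travelling wave in place of the normal distribution function. For one Brownian motion run for time $T$, a $1$-Lipschitz functional can have variance $T$. For the maximum of such a functional over a BBM, we obtain a bound that does not depend on $T$, and the worst case is the rightmost particle as $T\to\infty$.

The intuition is as follows. Consider the conditional probability that a given particle has a descendant in the target set, and the rate at which this probability increases when the set is enlarged. The particle's motion affects the probability no faster than enlargement does, since any displacement can be undone by enlarging the set. So if enlargement has little effect, then the motion can be neglected, and branching alone makes the effect of enlargement grow. The balance between the two mechanisms is described by the travelling wave. Our proof is a maximum principle for the nonlinear Fisher--KPP semigroup. It is in the spirit of Bakry and Ledoux's proof \cite{BL} of Bobkov's inequality \cite{Bob}, and of the comparison of steepness in \cite{KPP}.

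Concentration does not say where the maximum is. In Section \ref{s:spine} we combine it with a capacity estimate, of the kind developed by Evans \cite{Ev}, Lyons \cite{Ly} and Pemantle and Peres \cite{PP}. This shows that the spine method of \cite{HR1} can always be made accurate up to a bounded enlargement of the set of paths.

Finally, Section \ref{s:ext} goes beyond BBM. For Gaussian branching random walks we prove that half-spaces are exactly optimal at every depth. We then remove the Gaussian assumption, and lastly the tree.

\section{Main results}

\subsection{Initial definitions}
Our BBM starts with one particle at the origin of $\Rb^d$. Particles move as independent standard Brownian motions and split into two at rate $r>0$. Write $N(t)$ for the set of particles alive at time $t$. Fix $T>0$, let $\Cc$ be the space of continuous paths $[0,T]\to\Rb^d$ started at $0$, and let $\Wb$ be Wiener measure on $\Cc$, with natural filtration $(\Gg_t)$. Each $u\in N(T)$ has an ancestral path $X_u\in\Cc$. For $A\subseteq\Cc$ set
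\[\hat N(A)=\#\{u\in N(T):X_u\in A\},\qquad H(A)=\Pb(\hat N(A)>0).\]

Let $\ell(h)\in[0,\infty]$ be the Euclidean length of $h\in\Cc$, and define
\[A^\rho=\{\omega+h:\omega\in A,\ \ell(h)\le\rho\}.\]
If $A$ is Borel then $A^\rho$ is analytic, and hence universally measurable. We call a Borel function $F:\Cc\to\Rb$ \emph{$1$-Lipschitz} if $|F(\omega+h)-F(\omega)|\le\ell(h)$ for all $\omega$ and $h$. Since $\|h\|_\infty\le\ell(h)$, the set $A^\rho$ lies inside the uniform $\rho$-neighbourhood of $A$, and every function that is $1$-Lipschitz for the uniform norm is $1$-Lipschitz in our sense.

Put $\lambda_*=\sqrt{2r}$, and let $w$ be the critical travelling wave: the increasing solution, unique up to translation, of
\[\tfrac12w''-\lambda_*w'+rw(1-w)=0,\qquad w(-\infty)=0,\quad w(\infty)=1.\]
For $\rho\in\Rb$ define
\[\psi_\rho(p)=w\big(w^{-1}(p)+\rho\big),\qquad\psi_\rho(0)=0,\quad\psi_\rho(1)=1.\]
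Let $Y$ satisfy $\Pb(Y\ge-x)=w(x)$. This is the limit in law of the centred position of the rightmost particle \cite{KPP,McK}. It has exponential tails, and we write $\sigma_*^2=\Var Y$, a constant depending only on $r$.

\subsection{The main result}

\begin{thm}\label{t:iso}
For all $d$ and $T$, every Borel set $A\subseteq\Cc$ and every $\rho\ge0$,
\[H(A^\rho)\ge\psi_\rho(H(A)).\]
For each $d$, $p\in(0,1)$ and $\rho\ge0$, the infimum of $H(A^\rho)$ over all $T$ and all $A$ with $H(A)=p$ equals $\psi_\rho(p)$.
\end{thm}

\subsection{Maxima and numbers of particles}
Say that a real random variable $U$ is a \emph{contraction} of $V$ if $U$ has the law of $g(V)$ for some non-decreasing $1$-Lipschitz $g:\Rb\to\Rb$. In that case $\Var U\le\Var V$, and any two quantiles of $U$ are at least as close together as the same two quantiles of $V$. For $0<\lambda\le\lambda_*$, let $Z_\lambda$ be the limit of the additive martingale of one-dimensional BBM, or of the derivative martingale if $\lambda=\lambda_*$ (see Section \ref{s:waves}).

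\begin{thm}\label{t:max}
Let $F$ be $1$-Lipschitz, let $\beta>0$, and put
\[M=\max_{u\in N(T)}F(X_u),\qquad\Xi_\beta=\sum_{u\in N(T)}e^{\beta F(X_u)}.\]
\begin{enumerate}
\item[(i)] $M$ is a contraction of $Y$. In particular $\Var M\le\sigma_*^2$.
\item[(ii)] Let $\Gamma$ be an independent standard Gumbel variable and let $\lambda=\beta\wedge\lambda_*$. Then $\beta^{-1}(\log\Xi_\beta+\Gamma)$ is a contraction of $\lambda^{-1}(\log Z_\lambda+\Gamma)$. In particular, if $\beta<\lambda_*$ then $\Var\log\Xi_\beta\le\Var\log Z_\beta<\infty$.
\end{enumerate}
Both variance bounds are attained in the limit $T\to\infty$ when $F(\omega)$ is a coordinate of $\omega(T)$.
\end{thm}

To locate $M$ we use changes of measure for a single particle. If $\Qb\ll\Wb$ is a probability measure with density $\zeta_t$ on $\Gg_t$, define its \emph{energy} by
\[\Ec(\Qb)=\Qb\Big[\int_0^T2re^{-rt}\zeta_t\,dt+e^{-rT}\zeta_T\Big].\]
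The quantity in brackets is the spine decomposition used in \cite{HR1}. With the convention $\sup\emptyset=0$, put
\[\nu(A)=\sup\big\{e^{rT}/\Qb[\zeta_T]:\ \Qb(A)=1,\ \Ec(\Qb)\le4\big\}.\]
Without the energy constraint this supremum would be $\Eb\hat N(A)$. The constraint discards the contribution to the mean from paths that no particle is likely to reach.

\begin{thm}\label{t:count}
\begin{enumerate}
\item[(i)] For every $1$-Lipschitz $F$,
\[\Big|\,\Eb\max_{u\in N(T)}F(X_u)-\sup\{\Qb[F]:\Ec(\Qb)\le4\}\Big|\le\sqrt3\,\sigma_*.\]
\item[(ii)] For every Borel $A\subseteq\Cc$ and every $\rho\ge0$,
\begin{align*}
\Pb\big(\hat N(A)>2e^{\lambda_*\rho}\,\nu(A^\rho)\big)&\le2\psi_{-\rho}(1/2),\\
\Pb\big(\hat N(A^\rho)<\tfrac12e^{-\lambda_*\rho}\,\nu(A)\big)&\le2\big(1-\psi_\rho(1/5)\big).
\end{align*}
\end{enumerate}
\end{thm}

The two bounds in (ii) decay exponentially in $\rho$, and do not depend on $A$, $T$ or $d$.

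\section{Examples}

\begin{ex}
Let $f:[0,\infty)\to\Rb^d$ be any continuous function. The radius of the narrowest inhabited tube about $f$ is
\[L_T=\min_{u\in N(T)}\sup_{s\le T}|X_u(s)-f(s)|.\]
By Theorem \ref{t:max}, $L_T-\Eb L_T$ has exponential tails, uniformly in $f$, $T$ and $d$. Letting $T\to\infty$ in Theorem \ref{t:iso}, the probability $s(L)$ of surviving for ever in the closed tube of radius $L$ satisfies
\[s(L+\rho)\ge\psi_\rho(s(L)).\]
So survival passes from unlikely to likely over a range of radii whose length is bounded independently of $f$. If $\Eb L_T$ is bounded, then almost surely some tube of finite radius is inhabited for ever. Otherwise
\[L_T=\Eb L_T+O(\log\Eb L_T)\quad\text{almost surely.}\]
To see this, note that $L_T$ is continuous and non-decreasing in $T$, and apply Borel--Cantelli along times $T_k$ with $\Eb L_{T_k}=k$.
\end{ex}

\begin{ex}
Let $A_L=\{\omega:|\omega(s)-f(s)|<L(s)\ \forall s\le T\}$, where $f$ and $L$ are merely continuous. Since $(A_L)^\rho\subseteq A_{L+\rho}$, Theorem \ref{t:count} gives
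\[\tfrac12e^{-\lambda_*\rho}\,\nu(A_{L-\rho})\le\hat N(A_L)\le2e^{\lambda_*\rho}\,\nu(A_{L+\rho})\]
outside an event whose probability is exponentially small in $\rho$. Thus the number of particles along any path is deterministic, up to a constant factor and a bounded change of radius. Such a change does affect the exponential growth rate in a tube of fixed radius, so this complements the exact rates of \cite{HR1} for smooth $f$ and does not contain them.
\end{ex}

\begin{ex}
Take $d=1$ and $F(\omega)=\inf_{s\le T}(\omega(s)-f(s))$. When $f(s)=\lambda_*s$, the variable $-M$ is the consistent maximal displacement, and we recover its tightness \cite{Rob} with no barrier estimates. The same bound holds for every other continuous $f$. Likewise $F(\omega)=|\omega(T)|$ gives the tightness in \cite{Mal}, and $|\omega(T)|$ may be replaced by plus or minus the distance from $\omega(T)$ to any set.
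\end{ex}

\begin{ex}
Working with length lets us change the motion. If $\sigma$ is a step function with $|\sigma|\le1$, then $\int_0^T\sigma(s)\cdot d\omega(s)$ is $1$-Lipschitz however often $\sigma$ jumps. So Theorem \ref{t:max} bounds the fluctuations of the maximum and of the free energy of variable-speed BBM, uniformly over such profiles.

Similarly, let $b$ be Lipschitz with $(b(t,x)-b(t,y))\cdot(x-y)\le0$. Adding $h$ to $\omega$ moves the solution of $dx=b(t,x)\,dt+d\omega$ by at most $\ell(h)$ in the uniform norm. Theorem \ref{t:max} therefore holds for the corresponding branching diffusion, for all functionals that are $1$-Lipschitz in that norm.
\end{ex}

\section{The travelling wave setup}

\subsection{The Fisher--KPP semigroup}
For measurable $G:\Cc\to[0,1]$ define
\[H(G)=1-\Eb\prod_{u\in N(T)}\big(1-G(X_u)\big),\]
so that $H(\ind_A)=H(A)$. The functional $H$ is monotone, and by the many-to-one formula
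\begin{equation}\label{e:cont}
|H(G)-H(G')|\le\Eb\sum_{u\in N(T)}|G-G'|(X_u)=e^{rT}\,\Wb|G-G'|.
\end{equation}

Write $\varphi(p)=rp(1-p)$, and write $C_b^\infty$ for the bounded smooth functions with bounded derivatives of all orders. For $g:\Rb^d\to[0,1]$ let
\[S_tg(x)=1-\Eb\prod_{u\in N(t)}\big(1-g(x+X_u(t))\big).\]
McKean's representation \cite{McK} says that, for $g\in C_b^\infty$, the function $v=S_tg$ is the unique bounded solution of $\partial_tv=\frac12\Delta v+\varphi(v)$ with initial value $g$. The operator $S_t$ is monotone, commutes with translations, and preserves the property of taking values in $(0,1)$. If $g$ is $C_b^\infty$ jointly in $x$ and some parameters, then so is $S_tg$, uniformly on bounded time intervals. Indeed $|N(t)|$ has all moments, so we may differentiate under the expectation.

\subsection{Waves and their profiles}\label{s:waves}
We use the following classical facts \cite{LS,Har,Kyp}. For a one-dimensional BBM, the almost sure limits
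\begin{align*}
Z_\lambda&=\lim_{t\to\infty}\sum_{u\in N(t)}e^{\lambda X_u(t)-(r+\lambda^2/2)t}\qquad(0<\lambda<\lambda_*),\\
Z_{\lambda_*}&=\lim_{t\to\infty}\sum_{u\in N(t)}(\lambda_*t-X_u(t))\,e^{\lambda_*X_u(t)-2rt}
\end{align*}
exist and lie in $(0,\infty)$. Moreover $w_\lambda(x)=1-\Eb\exp(-e^{\lambda x}Z_\lambda)$ solves
\begin{equation}\label{e:wave}
\tfrac12w_\lambda''-c_\lambda w_\lambda'+\varphi(w_\lambda)=0,\qquad c_\lambda=\lambda/2+r/\lambda.
\end{equation}
Thus $S_tw_\lambda=w_\lambda(\cdot+c_\lambda t)$, and we may take $w=w_{\lambda_*}$.

If $q:\Rb\to(0,1)$ is a smooth bijection with $q'>0$, we call $I=q'\circ q^{-1}$ its \emph{profile}. Since $I'(q)=q''/q'$, the profile is concave exactly when $q'$ is log-concave.

\begin{lem}\label{l:profile}
For $0<\lambda\le\lambda_*$, the profile $I_\lambda$ of $w_\lambda$ is concave, and
\begin{equation}\label{e:Ibound}
0<I_\lambda(p)\le-\lambda(1-p)\log(1-p)\le\lambda p.
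\end{equation}
\end{lem}

\begin{proof}
Put $V=\exp(-e^{\lambda x}Z_\lambda)$. Then $1-w_\lambda(x)=\Eb V$ and $w_\lambda'(x)=\lambda\Eb[-V\log V]$, so Jensen's inequality gives \eqref{e:Ibound}.

Write $I=I_\lambda$ and $k=\varphi/I$. Equation \eqref{e:wave} reads $I'=2c_\lambda-2k$, so it suffices to show that $k'>0$. Differentiating $kI=\varphi$ twice gives
\[Ik''+2(I'-k)k'=-2r.\]
Hence $k''<0$ at every zero of $k'$. So if $k'(p_0)\le0$, then $k'<0$ throughout $(p_0,1)$, and $I$ is convex there. Since $I(1-)=0$, the ratio $I(p)/(1-p)$ is then non-increasing on $(p_0,1)$. But this makes $k(p)=rp(1-p)/I(p)$ increasing there, a contradiction.
\end{proof}

We record three consequences. First, $w_\lambda\in C_b^\infty$, by \eqref{e:wave} and \eqref{e:Ibound}. Second, $w_\lambda$ approaches $0$ and $1$ exponentially fast, because $I_\lambda(p)\ge2I_\lambda(1/2)\min(p,1-p)$. Third,
\begin{equation}\label{e:psi}
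\psi_\rho(p)\le e^{\lambda_*\rho}p\qquad(\rho\ge0).
\end{equation}

\section{Isoperimetry for sets of paths}

\subsection{Comparing with a one-dimensional solution}
In the next lemma, $x$ should be read as the current displacement of a particle, and $a$ as the amount by which the target has been enlarged. We allow $r=0$ and a time-dependent profile for use in Section \ref{s:ext}.

\begin{lem}\label{l:comp}
Let $r\ge0$ and $\tau>0$. Suppose that $q\in C_b^\infty(\Rb)$ and that, for each $t\in[0,\tau]$, the one-dimensional solution $q_t=S_tq$ is a bijection onto $(0,1)$ with positive derivative and concave profile $I(t,\cdot)$. Let $g:\Rb^d\times\Rb\to(0,1)$ be $C_b^\infty$, and suppose that
\[|\nabla_xg|\le\partial_ag\qquad\text{and}\qquad I(0,g)\le\partial_ag.\]
Then $v(t,x,a)=S_t[g(\cdot,a)](x)$ satisfies $I(t,v)\le\partial_av$ for all $t\le\tau$.
\end{lem}

\begin{proof}
The first hypothesis is equivalent to
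\begin{equation}\label{e:cone}
g(x+y,a+|y|)\ge g(x,a)\qquad\text{for all }x,y,a.
\end{equation}
This property is preserved by $S_t$, so $|\nabla_xv|\le\partial_av$ at all times.

Let primes on $I$ denote derivatives in its second argument. With $I$ evaluated at $(t,q_t)$, we have $q_t'=I$, $q_t''=II'$ and $q_t'''=II'^2+I^2I''$. Differentiating $q_t'=I(t,q_t)$ in $t$, and using the equation for $q_t$, gives
\[\partial_tI=\tfrac12I^2I''+\varphi'I-\varphi I'.\]
Fix $a$ and set $D=I(t,v)-\partial_av$. Since $(\partial_t-\frac12\Delta)\partial_av=\varphi'(v)\partial_av$, we obtain, with $I$ now evaluated at $(t,v)$,
\begin{align*}
(\partial_t-\tfrac12\Delta)D&=\partial_tI+\varphi(v)I'-\tfrac12I''|\nabla_xv|^2-\varphi'(v)\partial_av\\
&=\tfrac12I''\big(I^2-|\nabla_xv|^2\big)+\varphi'(v)D.
\end{align*}
Wherever $D>0$ we have $|\nabla_xv|\le\partial_av<I$. By concavity, $(\partial_t-\frac12\Delta)D\le rD$ at all such points.

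The function $D$ is bounded, and non-positive at time $0$. Suppose that it is positive somewhere. Then for small $\delta>0$ the function
\[e^{-rt}D-\delta\big(|x|^2+(d+1)t\big)\]
attains a positive maximum over $[0,\tau]\times\Rb^d$, at a point where $t>0$ and $D>0$. Applying $\partial_t-\frac12\Delta$ to this function at that point gives a non-negative number, by maximality. By the previous paragraph it gives at most $-\delta$. This contradiction shows that $D\le0$.
\end{proof}

\subsection{From positions to paths}
Call $\theta:\Rb^2\to(0,1)$ \emph{$\lambda$-admissible} if $\theta\in C_b^\infty$ and
\[\partial_1\theta\ge0,\qquad\partial_2\theta\ge0,\qquad\partial_1\theta+\partial_2\theta\ge I_\lambda(\theta).\]
The following is the functional form of our inequality.

\begin{prop}\label{p:func}
Let $F$ be $1$-Lipschitz and $\theta$ be $\lambda$-admissible, and put $\Phi(a)=H\big(\theta(F+a,a)\big)$. Then $w_\lambda^{-1}(\Phi(a))-a$ is non-decreasing in $a$.
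\end{prop}

\begin{proof}
Suppose first that $F(\omega)=\tilde F(x_1,\dots,x_n)$, where the $x_i$ are the increments of $\omega$ over successive intervals of length $\tau=T/n$, and where $\tilde F\in C_b^\infty$ has $|\nabla_{x_i}\tilde F|\le1$ for each $i$. Define $g_n=\theta(\tilde F+a,a)$ and
\[g_{k-1}(x_1,\dots,x_{k-1},a)=S_\tau\big[g_k(x_1,\dots,x_{k-1},\cdot,a)\big](0).\]
The branching property gives $g_0=\Phi$. We claim that for every $k$,
\[|\nabla_{x_i}g_k|\le\partial_ag_k\quad(i\le k),\qquad I_\lambda(g_k)\le\partial_ag_k.\]
For $k=n$ this follows from admissibility. The first inequalities pass from $k$ to $k-1$ by the monotonicity of $S_\tau$, once they are written in the form \eqref{e:cone}. The last passes from $k$ to $k-1$ by Lemma \ref{l:comp}, applied in the variable $x_k$ with $q=w_\lambda$. Here the profile is $I_\lambda$ at all times, and is concave by Lemma \ref{l:profile}. For $k=0$ the claim says that $\Phi'\ge I_\lambda(\Phi)$, that is, $(w_\lambda^{-1}\circ\Phi)'\ge1$.

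By \eqref{e:cont}, the conclusion is preserved when $F$ converges in $\Wb$-probability. We may therefore assume, by truncation, that a general $F$ is bounded. Under $\Wb$ the path is the sum of the polygon with increments $x_1,\dots,x_n$ and an independent concatenation of Brownian bridges. Let $\tilde F_n(x_1,\dots,x_n)$ be the average of $F$ over the bridges. Changing $x_i$ by $y$ adds a path of length $|y|$ to the polygon, so $\tilde F_n$ is $1$-Lipschitz in each $x_i$. Its mollifications are of the form already treated, and converge to it uniformly. Finally $\tilde F_n\to F$ almost surely along $n=2^j$, by martingale convergence.
\end{proof}

We now pass to sets. Each particle is retained only with probability $p$, which will let us count particles in Section \ref{s:spine}.

\begin{prop}\label{p:thin}
For Borel $A\subseteq\Cc$, $p\in(0,1]$ and $\rho\ge0$,
\[H\big(\psi_\rho(p)\ind_{A^\rho}\big)\ge\psi_\rho\big(H(p\ind_A)\big).\]
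\end{prop}

\begin{proof}
The case $\rho=0$ is trivial. By \eqref{e:cont} and the inner regularity of $\Wb$, we may assume that $p<1$ and that $A$ is compact and non-empty. Length is lower semicontinuous for the uniform norm. Hence $\operatorname{dist}(\omega)=\inf_{\omega'\in A}\ell(\omega-\omega')$ is attained, and $\{\operatorname{dist}\le s\}=A^s$ is closed for each $s$. Thus $F=-\min(\operatorname{dist},\rho+1)$ is Borel and $1$-Lipschitz.

Let $b=w^{-1}(p)$, and for $K\ge1$ define
\[\theta_K(y,a)=w\big(-\log(e^{-Ky}+e^{-a-b})\big).\]
The two partial derivatives of the argument of $w$ are $K\alpha$ and $1-\alpha$ for some $\alpha\in(0,1)$, and its higher derivatives are bounded. So $\theta_K$ is $\lambda_*$-admissible. For $0<\delta<\rho$, Proposition \ref{p:func} gives
\[H\big(\theta_K(F+\rho,\rho)\big)\ge\psi_{\rho-\delta}\Big(H\big(\theta_K(F+\delta,\delta)\big)\Big).\]
The function $\theta_K(F+\rho,\rho)$ is at most $\psi_\rho(p)$, and tends to $0$ outside $A^\rho$ as $K\to\infty$. The function $\theta_K(F+\delta,\delta)$ tends to $\psi_\delta(p)\ge p$ on $A$. Let $K\to\infty$, and then $\delta\to0$.
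\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iso}]
The inequality is the case $p=1$ of Proposition \ref{p:thin}. For sharpness, let $R_T$ be the largest first coordinate of a particle at time $T$. Its law has no atoms, so we can choose $a_T$ with $\Pb(R_T\ge a_T)=p$. The half-space $A=\{\omega:\omega_1(T)\ge a_T\}$ has $H(A)=p$ and $H(A^\rho)=\Pb(R_T\ge a_T-\rho)$. This tends to $\psi_\rho(p)$, because $R_T$ converges in law to $Y$ after centring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:max}]
We start with a general observation. Suppose that $q(x)=\Pb(V\ge-x)$ is a bijection from $\Rb$ onto $(0,1)$, and that for all $a$, $x$ and $\rho\ge0$,
\begin{equation}\label{e:disp}
\Pb(U\ge a)\ge q(x)\quad\Longrightarrow\quad\Pb(U\ge a-\rho)\ge q(x+\rho).
\end{equation}
Set $g(y)=\max\{a:\Pb(U\ge a)\ge q(-y)\}$. Then $g$ is non-decreasing, and $g(V)$ has the law of $U$ because $q(-V)$ is uniform. Also \eqref{e:disp} gives $g(y-\rho)\ge g(y)-\rho$. So $U$ is a contraction of $V$.

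For (i), we have $\{F\ge a\}^\rho\subseteq\{F\ge a-\rho\}$, so Theorem \ref{t:iso} gives \eqref{e:disp} with $U=M$ and $q=w$.

For (ii), we use the generating function of Derrida and Spohn \cite{DS}. The function $\theta(y,a)=1-\exp(-e^{\beta y})$ has $\partial_1\theta=-\beta(1-\theta)\log(1-\theta)$, so it is $\lambda$-admissible by \eqref{e:Ibound}. With this choice,
\[\Phi(a)=1-\Eb\exp(-e^{\beta a}\Xi_\beta)=\Pb\big(\beta^{-1}(\log\Xi_\beta+\Gamma)\ge-a\big).\]
Similarly $w_\lambda(x)=\Pb(\lambda^{-1}(\log Z_\lambda+\Gamma)\ge-x)$. So Proposition \ref{p:func} gives \eqref{e:disp} with $q=w_\lambda$. The variance bound follows on subtracting $\Var\Gamma$.

Finally let $F(\omega)=\omega_1(T)$. After centring, $M$ converges in law to $Y$, and $\log\Xi_\beta$ converges to $\log Z_\beta$ if $\beta<\lambda_*$. Variance is lower semicontinuous under convergence in law, so the variances converge to their upper bounds.
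\end{proof}

\section{Showing that a good change of measure always exists}\label{s:spine}

For $p\in(0,1]$, let $\Ec_p(\Qb)$ be defined as $\Ec(\Qb)$ but with the term $e^{-rT}\zeta_T$ divided by $p$. The next lemma is a continuous-time form of the capacity estimates in \cite{Ev,Ly,PP}. On its own it determines probabilities only up to a factor of $2$, so it cannot show that an event is almost certain. That is what the isoperimetric inequality adds.

\begin{lem}\label{l:cap}
Let $A$ be universally measurable and let $h=H(p\ind_A)$. Every $\Qb\ll\Wb$ with $\Qb(A)=1$ satisfies $h\ge1/\Ec_p(\Qb)$. If $h>0$, then some such $\Qb$ satisfies
\[\Ec_p(\Qb)\le2/h\qquad\text{and}\qquad e^{-rT}\Qb[\zeta_T]\le p/h.\]
\end{lem}

\begin{proof}
Removing a $\Wb$-null set, we may assume that $A$ is Borel. Mark each particle of $N(T)$ independently with probability $p$. Then $h$ is the probability that some marked particle has its path in $A$. Given $\Qb$, let
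\[Z=p^{-1}e^{-rT}\sum_{u\text{ marked}}\zeta_T(X_u).\]
The many-to-one formula gives $\Eb Z=1$. The many-to-two formula \cite{HR3} states that, for $G\ge0$,
\[\Eb\sum_{u\ne u'}G(X_u)G(X_{u'})=\int_0^T2re^{2rT-rt}\,\Wb\big[\Wb[G|\Gg_t]^2\big]\,dt.\]
It gives $\Eb Z^2=\Ec_p(\Qb)$. By Cauchy--Schwarz, $h\ge\Pb(Z>0)\ge1/\Ec_p(\Qb)$.

For the converse, let $v_t(\omega)$ be the probability that a particle with history $\omega|_{[0,t]}$ has a marked descendant whose path is in $A$. Then $v_0=h$ and $v_T=p\ind_A$. Splitting at the next branching time gives
\[e^{-rt}(1-v_t)=\Wb\Big[e^{-rT}(1-v_T)+\int_t^Tre^{-rs}(1-v_s)^2\,ds\,\Big|\,\Gg_t\Big].\]
Hence $v$ has a continuous version under $\Wb$, and $v_t+\int_0^trv_s(1-v_s)\,ds$ is a martingale. Put $\Lambda_t=r\int_0^tv_s\,ds$. By the product rule,
\[\zeta_t=h^{-1}v_t\,e^{rt-\Lambda_t}\]
is a bounded martingale with mean one. It defines a measure $\Qb$ with $\Qb(A)=1$. Along almost every path,
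\[\int_0^T2re^{-rt}\zeta_t\,dt=\frac2h(1-e^{-\Lambda_T}),\qquad e^{-rT}\zeta_T\le\frac ph\,e^{-\Lambda_T},\]
and both bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
(i) Suppose that $\Ec(\Qb)\le4$, and define $Z$ as above with $p=1$. Then $\Eb Z=1$ and $\Var Z\le3$. The many-to-one formula gives $\Qb[F^+]\le\Eb[ZM^+]<\infty$, and
\[\Qb[F]\le\Eb[ZM]=\Eb M+\operatorname{Cov}(Z,M)\le\Eb M+\sqrt3\,\sigma_*\]
by Theorem \ref{t:max}. Conversely, let $m$ be a median of $M$. Then $H(\{F\ge m\})\ge1/2$, so Lemma \ref{l:cap} gives $\Qb$ with $\Ec(\Qb)\le4$ and $\Qb[F]\ge m\ge\Eb M-\sigma_*$.

(ii) Let $k$ be the least integer greater than $2e^{\lambda_*\rho}\nu(A^\rho)$, and put $p=1/k$ and $p'=\psi_\rho(p)$. If the first bound fails, then
\[H(p\ind_A)\ge(1-e^{-1})\,\Pb(\hat N(A)\ge k)\ge\psi_{-\rho}(1/2).\]
Proposition \ref{p:thin} then gives $H(p'\ind_{A^\rho})\ge1/2$. By Lemma \ref{l:cap} and \eqref{e:psi},
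\[\nu(A^\rho)\ge\frac1{2p'}\ge\frac k2\,e^{-\lambda_*\rho},\]
which contradicts the choice of $k$.

For the second bound we may assume that $\nu(A)>0$. Take $\Qb$ with $\Qb(A)=1$ and $\Ec(\Qb)\le4$. Put $n=e^{rT}/\Qb[\zeta_T]$, $p=\min(1,1/n)$ and $p'=\psi_\rho(p)\le e^{\lambda_*\rho}/n$. Then $\Ec_p(\Qb)\le5$, so $H(p\ind_A)\ge1/5$. Proposition \ref{p:thin} gives
\[\Eb\big[(1-p')^{\hat N(A^\rho)}\big]\le1-\psi_\rho(1/5).\]
On the event $\{\hat N(A^\rho)<\frac12e^{-\lambda_*\rho}n\}$ the integrand is at least $1-p'\hat N(A^\rho)\ge1/2$. So this event has probability at most $2(1-\psi_\rho(1/5))$. Now let $n$ increase to $\nu(A)$.
\end{proof}

\section{Extending the class of processes}\label{s:ext}

In this section a path is a sequence $(x_1,\dots,x_n)$ of increments. A measurable function $F$ is called $1$-Lipschitz if it is $1$-Lipschitz in each $x_k$ separately.

\subsection{Gaussian branching random walks}
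Consider a tree of depth $n$ in which each vertex of generation $k-1$ has $b_k\ge1$ children. Each vertex of generation $k$ carries an independent centred Gaussian vector in $\Rb^d$ with covariance $\sigma_k^2\,\mathrm{Id}$, where $\sigma_k>0$. Let $M$ be the maximum of $F$ over the sequences read from the root to the leaves. Let $R$ be the maximum, over the same sequences, of the first coordinate of $x_1+\dots+x_n$.

\begin{thm}\label{t:gauss}
For every $1$-Lipschitz $F$, the maximum $M$ is a contraction of $R$.
\end{thm}

Take $F$ to be minus the distance to a set, for the metric $\sum_k|x_k-y_k|$. The theorem then says that, among sets hit with a given probability, the half-spaces defined by a coordinate of $x_1+\dots+x_n$ minimise the probability of hitting the closed $\rho$-neighbourhood. For $n=b_1=1$ this is the Gaussian isoperimetric inequality.

\begin{proof}
By the Arzel\`a--Ascoli theorem, being a contraction is preserved when both variables converge in law. So we may assume that $F\in C_b^\infty$. Let $q_n$ be the distribution function of a centred Gaussian with variance $\eps>0$, and let $g_n=q_n(F+a)$. With $P_t$ the heat semigroup and $\Theta_k(p)=1-(1-p)^{b_k}$, define
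\[q_{k-1}=\Theta_k\big(P_{\sigma_k^2}q_k\big),\qquad g_{k-1}=\Theta_k\Big(P_{\sigma_k^2}\big[g_k(x_1,\dots,x_{k-1},\cdot,a)\big](0)\Big).\]
Each $q_k'$ is log-concave, as in Bachmann \cite{Bac}. Indeed Gaussian convolution preserves log-concavity, and if $q'$ is log-concave then so are $1-q$ and $b(1-q)^{b-1}q'$.

As in Proposition \ref{p:func}, we have $|\nabla_{x_i}g_k|\le\partial_ag_k$. The inequality $\partial_a[q_k^{-1}(g_k)]\ge1$ holds for $k=n$. It is preserved by the heat semigroup, by Lemma \ref{l:comp} with $r=0$, and it is unchanged when $\Theta_k$ is applied to both functions. So it holds for $k=0$.

Now $g_0(a)=\Pb(M_\eps\ge-a)$ and $q_0(a)=\Pb(R_\eps\ge-a)$, where $M_\eps$ and $R_\eps$ are the two maxima after an independent Gaussian of variance $\eps$ has been added to the value at each leaf. By \eqref{e:disp}, $M_\eps$ is a contraction of $R_\eps$. Let $\eps\to0$.
\end{proof}

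\subsection{General increments}
Let $\kappa\in(0,1]$. Say that a probability measure $\mu$ on a metric space is \emph{$\kappa$-expanding} if
\[\mu(B')\ge\mu(B)+\kappa\mu(B)(1-\mu(B))\]
whenever $B$ and $B'$ are measurable and $B'$ contains every point within distance $1$ of a point of $B$. Every measure on a space of diameter at most $1$ is $1$-expanding. Every measure satisfying a Cheeger inequality is $\kappa$-expanding for some $\kappa$.

\begin{thm}\label{t:brw}
Label the non-root vertices of a binary tree of depth $n$ independently, using a $\kappa$-expanding law $\mu_k$ in generation $k$. Let $M$ be the maximum of a $1$-Lipschitz $F$ over the root-to-leaf sequences, and let $p(a)=\Pb(M\ge a)$. Then
\[p(a-1)\ge p(a)+\frac{\kappa^2}{80}\,p(a)(1-p(a))\qquad\text{for all }a.\]
In particular $M$ has exponential tails about its median, with constants depending only on $\kappa$.
\end{thm}

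For example, the Hamming distance from any non-empty set of words over a finite alphabet to the nearest word in the tree has variance bounded by an absolute constant. The idea of propagating a tail ratio through the recursion is that of \cite{BZ}. Here the ratio must be controlled for every history at once.

\begin{proof}
Put $\eps=\kappa^2/80$ and $\psi(p)=p+\eps p(1-p)$. Define
\[g_n(x,a)=\ind_{\{F(x)\ge-a\}},\qquad g_{k-1}=1-\Big(1-\int g_k\,\mu_k(dx_k)\Big)^2,\]
so that $g_0(a)=p(-a)$. By monotonicity of the recursion, $g_k(y,a+1)\ge g_k(x,a)$ whenever $y$ is obtained by moving one coordinate of $x$ a distance at most $1$. We prove by backward induction that $g_k(x,a+1)\ge\psi(g_k(x,a))$. This holds for $k=n$, because $\psi$ fixes $0$ and $1$.

Fix $x_1,\dots,x_{k-1}$ and $a$. Regard $U=g_k(\cdot,a)$ and $V=g_k(\cdot,a+1)$ as functions of $x_k$, and write $\mu=\mu_k$. We first follow Cheeger's argument. Let $m_0$ be a median of $U$, let $\Omega(t)=\frac12(t-m_0)|t-m_0|$, and let $\delta=V-U$. The set $\{V>t\}$ contains the $1$-neighbourhood of $\{U>t\}$, so
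\[\mu[\Omega(V)-\Omega(U)]\ge\kappa\int|t-m_0|\,\mu(U>t)\,\mu(U\le t)\,dt\ge\frac\kappa4\,\mu[(U-m_0)^2].\]
On the other hand,
\[\Omega(V)-\Omega(U)\le|U-m_0|\delta+\frac{\delta^2}2\le\frac\kappa8(U-m_0)^2+\frac5{2\kappa}\delta^2.\]
Writing $s=\Var_\mu U$, we conclude that $s\le20\kappa^{-2}\mu[\delta^2]=\mu[\delta^2]/(4\eps)$.

By the induction hypothesis, $\delta=\eps U(1-U)+\gamma$ with $0\le\gamma\le1$. Let $m=\mu[U]$ and $z=m(1-m)$. Since $|U(1-U)-z|\le|U-m|$,
\[\mu[\delta^2]\le4\eps^2(z^2+s)+2\mu[\gamma].\]
Combining the last two bounds gives $\eps s\le2\eps^2z^2+\mu[\gamma]$. Therefore
\[\mu[V]=m+\eps(z-s)+\mu[\gamma]\ge m+\eps z-2\eps^2z^2,\]
and so $1-\mu[V]\le(1-m)(1-\eps m+2\eps^2m^2)$. Squaring, and using $5\eps\le1$, we find
\begin{align*}
(1-\mu[V])^2&\le(1-m)^2(1-2\eps m+5\eps^2m^2)\\
&\le(1-m)^2(1-2\eps m+\eps m^2)=1-\psi\big(1-(1-m)^2\big).
\end{align*}
This is the claim for $k-1$.
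\end{proof}

\subsection{Fields without a tree}
For the planar Gaussian free field, a soft argument gives tightness of the maximum along a subsequence \cite{BDZ}. Full tightness, for this and other log-correlated Gaussian fields, was proved by locating the maximum \cite{BZ2,DRZ}. For fields with bounded increments we can avoid locating it, and can treat all Lipschitz functionals.

Let $\xi_{k,z}$, for $1\le k\le n$ and $z\in\mathbb Z^d$, be independent random $1$-Lipschitz functions $\Rb^d\to\Rb$ that vanish outside $(-1,1)^d$. Their laws may depend on $k$ but not on $z$. For a $1$-Lipschitz $F:\Rb^n\to\Rb$ put
\[\chi_k(x)=\sum_z\xi_{k,z}(2^kx-z),\qquad\mathcal X(x)=F(\chi_1(x),\dots,\chi_n(x)),\qquad M=\max_{[0,1]^d}\mathcal X.\]
When $F$ is the sum, this includes log-correlated wavelet series with bounded coefficients.

\begin{thm}\label{t:field}
Let $p(a)=\Pb(M\ge a)$ and $C=2^{d+5}$. Then
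\[p(a)-p(a+C)\ge\frac{p(a)(1-p(a))^2}{6000}\qquad\text{for all }a.\]
In particular $M$ is tight about its median, uniformly in $n$, $F$ and the laws of the $\xi_{k,z}$.
\end{thm}

\begin{proof}
Fix $a$ and $\eps\in(0,1]$, and write $p=p(a)$ and $\delta=p(a)-p(a+C)$. Let $x^*$ be the lexicographically first maximiser of $\mathcal X$ in $[0,1]^d$. Let $\Sigma$ be the set of first coordinates of the points of $[0,1]^d$ at which $\mathcal X\ge a$. For $0\le j\le2^k$, the \emph{block} $(k,j)$ is the family $(\xi_{k,z}:z_1=j)$, and we put
\[B_{k,j}(s)=\{x\in[0,1]^d:|2^kx_1-j|\le s\}.\]
We have $|\chi_k|\le2^d$, and $\chi_k$ is $2^{d+k}$-Lipschitz. This gives two facts.
\begin{enumerate}
\item[(a)] Within the cube, the block $(k,j)$ affects $\mathcal X$ only on $B_{k,j}(1)$, and by less than $C$.
\item[(b)] Translating $x_1$ by $i2^{-k}$, for an integer $|i|\le12$, changes $(\chi_1,\dots,\chi_k)$ by at most $C$ in $\ell^1$. It also preserves the joint law of the fields $\chi_{k+1},\dots,\chi_n$.
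\end{enumerate}

\emph{The exploration.} We reveal blocks scale by scale, and stop wherever the maximum has become likely to be close to $a$. Let $D_0=[0,1]^d$. At step $k$, call $(k,j)$ \emph{active} if $B_{k,j}(12)$ meets $D_{k-1}$, and reveal all active blocks $(k,j)$. Let $\Hg_k$ be generated by everything revealed so far. Given $\Hg_k$, the unrevealed blocks are independent and have their original laws. For active $(k,j)$ define
\begin{align*}
\beta_{k,j}&=\Pb\big(a\le M<a+C,\ x^*\in B_{k,j}(1)\,\big|\,\Hg_k\big),\\
\mu_{k,j}&=\Pb\big(M\ge a+C,\ x^*\in B_{k,j}(8)\,\big|\,\Hg_k\big).
\end{align*}
Call an active block \emph{bad} if $\beta_{k,j}>\eps\mu_{k,j}$, and \emph{good} otherwise. Form $D_k$ by removing from $D_{k-1}$ the sets $B_{k,j}(8)$ with $(k,j)$ bad.

Suppose that $(k,j)$ is bad and that $(k',j')$ is active, with $k'>k$. In the first coordinate, every point of $B_{k',j'}(1)$ is within $13\cdot2^{-k'}<7\cdot2^{-k}$ of $D_k$. So $B_{k',j'}(1)$ is disjoint from $B_{k,j}(1)$. Hence each point lies in $B_{k,j}(1)$ for at most three bad blocks, and
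\begin{equation}\label{e:bad}
\Eb\sum_{\text{bad}}\beta_{k,j}\le3\delta,\qquad\Pb(M\ge a+C,\ x^*\notin D_n)\le\Eb\sum_{\text{bad}}\mu_{k,j}\le\frac{3\delta}\eps.
\end{equation}

Let $p_k=\Pb(M\ge a\,|\,\Hg_k)$. Every block affecting $D_n$ has been revealed. So the event that $\mathcal X\ge a$ somewhere in $D_n$ belongs to $\Hg_n$, and $p_n=1$ on it. By \eqref{e:bad},
\begin{equation}\label{e:end}
\Eb[p_n(1-p_n)]\le\Pb(M\ge a,\ x^*\notin D_n)\le\delta+3\delta/\eps.
\end{equation}

\emph{The variance of $p_n$.} By (a), resampling an active block $(k,j)$ lowers $p_k$ by at most
\[\pi_{k,j}=\Pb\big(a\le M<a+C,\ 2^k\Sigma\subseteq[j-1,j+1]\,\big|\,\Hg_k\big)\le\beta_{k,j}.\]
The Efron--Stein inequality \cite[Theorem 3.1]{BLM} bounds the variance of a function $U$ of independent variables by $\sum_j\Eb(U-U^{(j)})_+^2$, where $U^{(j)}$ is obtained by resampling the $j$th variable. Applying it to $p_k$ given $\Hg_{k-1}$, and summing over $k$, gives
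\begin{equation}\label{e:ES}
\Var p_n\le\Eb\sum_{\text{active}}\pi_{k,j}^2\le3\delta+\Eb\sum_{\text{good}}\pi_{k,j}^2.
\end{equation}

\emph{The good blocks.} Let $(k,j)$ be good, with $j\le2^k-5$. Consider the three parts of the cube given by
\[2^kx_1\le j+1,\qquad j+4\le2^kx_1\le j+5,\qquad2^kx_1\ge j+8.\]
We claim that the restrictions of $\mathcal X$ to these parts are independent given $\Hg_k$. A block of scale $k'\ge k$ is too narrow to affect two of them. If a block $(k',j')$ with $k'<k$ affects two of them, then $B_{k',j'}(1)$ meets $B_{k,j}(8)$. Since $(k,j)$ is active, $B_{k',j'}(11)$ then meets $D_{k-1}\subseteq D_{k'-1}$, so the block has been revealed. This proves the claim.

The set $B_{k,j}(8)$ is covered by $16$ translates of the middle part, each of the kind allowed in (b). Conditioning on all the $\xi_{k',z}$ with $k'\le k$ and applying (b), we obtain
\[\pi_{k,j}\le\eps\mu_{k,j}\le16\eps\,\Pb\big(2^k\Sigma\cap[j+4,j+5]\ne\emptyset\,\big|\,\Hg_k\big).\]
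Directly from its definition, we also have
\[\pi_{k,j}\le\Pb\big(2^k\min\Sigma\in[j-1,j+1],\ 2^k\Sigma\cap[j+8,\infty)=\emptyset\,\big|\,\Hg_k\big).\]
The first of these events depends on the middle part, and the second on the outer parts. Multiplying the two bounds therefore gives
\[\pi_{k,j}^2\le16\eps\,\Pb\big(2^k\min\Sigma\in[j-1,j+1],\ 2^k\max\Sigma\in[j+4,j+8]\,\big|\,\Hg_k\big).\]
This last event forces $M\ge a$ and $3\le2^k\operatorname{diam}\Sigma\le9$. It can hold for at most two values of $k$, and for at most three values of $j$ with each. So these blocks contribute at most $96\eps p$ to \eqref{e:ES}.

Exchanging left and right, the good blocks with $j\ge5$ also contribute at most $96\eps p$. Only nine pairs $(k,j)$ are in neither class, and each contributes at most $\eps p$, since $\pi_{k,j}\le\eps p_k$ for a good block.

Combining this with \eqref{e:end} and \eqref{e:ES},
\[p(1-p)=\Var p_n+\Eb[p_n(1-p_n)]\le201\eps p+7\delta/\eps.\]
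We may assume that $p<1$, and the choice $\eps=(1-p)/402$ completes the proof.
\end{proof}

Two questions are left open by our arguments. Theorem \ref{t:iso} identifies the optimal bound over all horizons, but we have not identified the optimal sets for BBM at a fixed time $T$, as Theorem \ref{t:gauss} does for deterministic trees. Also, fact (b) uses the boundedness of the increments, so Theorem \ref{t:field} does not cover Gaussian log-correlated fields. We expect the maximum of every Lipschitz functional to be tight for those fields too.

\end{document}
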